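# Formally symplectic manifolds have symplectic double branched covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed almost complex manifold of dimension $2n\ge 6$, and let $a\in H^2(M;\mathbb Z)$ satisfy $a^n>0$. We prove that a double cover of $M$, branched along a smooth submanifold dual to a multiple of $a$, carries a symplectic form in the pulled-back class. The covering map is $n$-connected. We deduce that closed symplectic manifolds satisfy only the obvious homotopical restriction below the middle dimension, and that K-contact manifolds satisfy none. We also characterize the fundamental groups of symplectically aspherical manifolds.

## 1. Introduction

The Hard Lefschetz theorem of Cappelletti-Montano, De Nicola and Yudin [CDY] restricts the topology of Sasakian manifolds, as the classical theorem does for Kähler manifolds. Behind such results lies a basic question. Which restrictions survive when integrability is dropped, that is, for K-contact and symplectic manifolds?

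Call $(M,J,a)$ *formally symplectic* if $M$ is a closed connected $2n$-manifold, $J$ is an almost complex structure, and $a\in H^2(M;\mathbb Z)$ satisfies $a^n[M]>0$. A well-known open conjecture [El, Conjecture 6.1] predicts that every such manifold of dimension at least six is symplectic. The analogous statement holds for open manifolds [Gr] and fails for closed four-manifolds [Ta]. The strongest general results I know for closed manifolds are the following.

- Gompf [Go1] realized every finitely presented group as the fundamental group of a closed symplectic manifold.
- Eliashberg and Murphy [EM] showed that if $M$ is almost complex and $Z$ is already symplectic, both of dimension at least six, then $M\#Z$ has a symplectic form with one conical singular point.
- Fine and Panov [FP] showed that every closed oriented even-dimensional manifold receives a map of positive degree from a symplectic manifold. Their construction does not prescribe the degree, the homotopy type or the symplectic class.
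- Simply connected K-contact manifolds with no Sasakian structure were obtained by special constructions in [HT, MT, Mn].

### Results

Let $A$ be the complex line bundle with $c_1(A)=a$. For a transverse section $u$ of $A^d$ and a divisor $m$ of $d$, put
$$X_m(u)=\{z\in A^{d/m}: z^m=u\}.$$
The projection $f:X_m(u)\to M$ is the $m$-fold cyclic cover branched along $u^{-1}(0)$.

**Theorem A.** *Let $(M,J,a)$ be formally symplectic of dimension $2n\ge6$. There are arbitrarily large even integers $d$, and transverse sections $u$ of $A^d$, with the following property. For every even divisor $m$ of $d$, in particular for $m=2$, the manifold $X=X_m(u)$ carries a symplectic form such that:*

1. *its cohomology class is $f^*a$;*
2. *its stable complex structure is the one induced from the total space of $A^{d/m}$;*
3. *the ramification locus is a symplectic submanifold.*

*Moreover $f:X\to M$ is $n$-connected.*

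**Theorem B.** *Under the same hypotheses, $M$ itself has a symplectic form in the class $a$ with a single conical singular point. Away from that point the form is in the homotopy class of $J$.*

A conical singular point is one near which the form is the negative end of the symplectization of a contact sphere. Thus Theorem B removes the symplectic summand $Z$ from the result of [EM].

**Theorem C.** *Let $2\le \ell\le n$, and let $B$ be a connected CW complex with finite $\ell$-skeleton. Let $a\in H^2(B;\mathbb Z)$ and $\mu\in H_{2n}(B;\mathbb Q)$ satisfy $\langle a^n,\mu\rangle>0$. Then there are a closed symplectic $2n$-manifold $(X,\omega)$ and an $\ell$-connected map $f:X\to B$ such that $[\omega]=f^*a$ and $f_*[X]$ is a positive multiple of $\mu$.*

The positivity hypothesis is clearly necessary.

**Corollary D.** *For every finite connected complex $K$ and every $n\ge2$, there is a closed regular K-contact $(2n+1)$-manifold with an $n$-connected map to $K$. For $n\ge 3$, there is a closed $(n-2)$-connected K-contact $(2n+1)$-manifold that is not homotopy equivalent to any closed Sasakian manifold.*

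**Corollary E.** *Let $n\ge2$.*

1. *A finitely presented group $G$ is the fundamental group of a closed symplectically aspherical $2n$-manifold if and only if some $a\in H^2(G;\mathbb R)$ has $a^n\neq0$.*
2. *Let $R$ be a simply connected rational Poincaré duality algebra of formal dimension $2n$, with an element $a\in R^2$ such that $a^n\ne0$. Then there are a closed simply connected symplectic $2n$-manifold $X$ and an injective ring map $R\to H^*(X;\mathbb Q)$ that is bijective in every degree other than $n$.*

Part 1 answers Question 6.1 of Kędra, Rudyak and Tralle [KRT], by showing that their necessary condition is sufficient.

We do not prove the existence conjecture for $M$ itself, and we obtain no bound on $d$.

### The method

Suppose first that $M$ contains a symplectic divisor dual to a multiple of $a$. Then [EM] gives a symplectic form outside a small hole with overtwisted boundary. Attaching one embedded Lagrangian disc to the hole would make its boundary a standard sphere, which could be filled. The required disc exists only as an immersion.

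We construct a Donaldson hypersurface that avoids the hole and two such discs, and links their double point loops in a prescribed way modulo 2. In the branched cover the double points come apart, much as in Papakyriakopoulos's tower construction. Each copy of the hole can then be filled.

Finally, cyclic covers of a smooth divisor embed in its normal bundle. So the theorem in one dimension supplies the symplectic divisor needed in the next.

## 2. Preliminaries

We pass freely between nondegenerate 2-forms and compatible almost complex structures. An oriented codimension-two submanifold $D$ of a stably complex manifold $M$ has a complex normal line bundle $\nu$. Its *induced* stable complex structure is the one determined by $TD\oplus\nu=TM|_D$.

**Lemma 2.1.** *Let $M$ be an oriented $2n$-manifold, $n\ge2$.*

(a) *If $M$ has homotopy dimension at most $2n-2$, then stably homotopic almost complex structures on $M$ are homotopic.*

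(b) *If $M$ is closed, connected and stably complex, then $\delta(M)=\frac12(c_n[M]-\chi(M))$ is an integer. If $\delta(M)=0$, the stable structure comes from an almost complex structure.*

*Proof.* Consider the fibrations $SO(2n)/U(n)\to SO(2n+2)/U(n+1)\to S^{2n}$. They show that $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected, which gives (a).

They also show that a stable structure is represented by some $J$ on $TM\oplus\mathbb Re_1\oplus\mathbb Re_2$. It comes from $TM$ if the sections $Je_1$ and $e_2$ of the sphere bundle of $TM\oplus \mathbb Re_2$ are homotopic. The only obstruction is an integer. Up to sign, twice this integer is the difference of the Euler numbers of the orthogonal complements of the two sections. These numbers are $c_n[M]$ and $\chi(M)$. ∎

Note that
$$\delta(M\#Q)=\delta(M)+\delta(Q)+1. \tag{2.1}$$

We use four known results. A Liouville field points inward along the negative end of a cobordism and outward along the positive end.

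**(EM)** [EM, Theorem 1.1]. Let $W^{2n}$, $n\geq 2$, be a connected cobordism between nonempty contact manifolds. Let $\eta$ be a nondegenerate 2-form that agrees with their symplectizations near the boundary. Suppose the negative end is overtwisted. If $n=2$, suppose the positive end is overtwisted too. Then $W$ has a Liouville form $\lambda$ inducing the given contact structures, with $d\lambda$ homotopic to $\eta$ relative to the boundary, up to positive scaling.

**(OT)** Contact $(+1)$-surgery on a Legendrian sphere $K\subset Y_+^{2n-1}$ produces a contact manifold $Y_-$ and a Weinstein cobordism from $Y_-$ to $Y_+$. This cobordism has one handle, of index $n$, with belt sphere $K$. The manifold $Y_-$ is overtwisted if $n\ge3$ and $K$ is loose [CMP, Theorem 1.1], or if $n=2$ and $K$ is stabilized [OS]. For $n\ge3$, every Legendrian is formally isotopic to a loose one [Mu].

**(GL)** (Gromov–Lees; see [Gr, EMi].) Let $\iota:D^n\to(W^{2n},d\lambda)$ be a smooth map. Suppose that near $\partial D^n$ it is an immersion with $\iota^*\lambda=0$, and that its differential there extends to a Lagrangian monomorphism $TD^n\to\iota^*TW$. Then $\iota$ can be $C^0$-approximated by Lagrangian immersions equal to $\iota$ near $\partial D^n$.

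**(DM)** (Donaldson [Do], Mohsen [Mo].) Let $V$ be a compact domain in an almost Kähler manifold with form $\omega$ and metric $g$. Let $L$ be a Hermitian line bundle with a connection of curvature $-2\pi i\omega$. Let $Z\subset V$ be a closed real hypersurface and put $\xi=TZ\cap JTZ$. There are $\epsilon>0$ and, for all large $k$, sections $s$ of $L^k$ such that, in the metric $kg$,
$$|s|+|\nabla s|+|\nabla\nabla s|=O(1),\qquad |\bar\partial s|+|\nabla\bar\partial s|=O(k^{-1/2}),$$
and

- (T1) at points of $V$ where $|s|<\epsilon$, we have $|\partial s|\ge\epsilon$;
- (T2) at points of $Z$ where $|s|<\epsilon$, we have $|(\partial s)|_\xi|\ge\epsilon$.

Here (T1) is Donaldson's theorem, whose proof is local and applies on any compact set. Mohsen's theorem for real hypersurfaces [Mo, §2.2] then gives (T2), by a perturbation small enough to preserve (T1).

## 3. Closed Donaldson hypersurfaces in symplectic caps

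**Proposition 3.1.** *Let $(V,\omega)$ be a compact symplectic $2n$-manifold with a collar $[-b,b]\times Z$ of $\partial V=\{-b\}\times Z$, on which $\omega=d(e^t\alpha)$. Let $L$ be a Hermitian line bundle with a connection of curvature $-2\pi i\omega$. Suppose $L$ has a unit section $\zeta$ over the collar with $\nabla\zeta=-2\pi i\,e^t\alpha\otimes\zeta$. Then, for a suitable compatible $J$ and all large $k$, there is a section $u$ of $L^k$ such that:*

(i) *$\operatorname{Re}(u/\zeta^k)>0$ near $\partial V$;*

(ii) *$|\bar\partial u|<|\partial u|$ along $\Sigma=u^{-1}(0)$, so $\Sigma$ is a closed symplectic submanifold;*

(iii) *the complement of an open tubular neighbourhood of $\Sigma$ is obtained from a collar of $\partial V$ by attaching handles of index at most $n$.*

*Proof.* Choose $J$ so that on the collar it preserves $\xi=\ker\alpha\cap\ker dt$ and sends $\partial_t$ to the Reeb field. Then $dt+i\alpha$ has type $(1,0)$. Take $s$ from (DM), applied to the hypersurface $\{0\}\times Z$. All norms are taken in $kg$.

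Let $\kappa(t)$ be a cutoff equal to $1$ for $t\le b/2$ and to $0$ near $b$. Put
$$\sigma=\kappa(t)\exp\bigl(-2\pi k(e^t-1)\bigr)\zeta^k,\qquad u=s+\sigma .$$
For $t\le b/2$ we have
$$\nabla\sigma=-2\pi k\,e^t(dt+i\alpha)\otimes\sigma .$$
In this region, therefore, $\bar\partial\sigma=0$, the derivative $\nabla\sigma$ vanishes on $\xi$, and $|\partial\sigma|$ is comparable to $\sqrt k\,|\sigma|$. For $t\ge b/2$, the section $\sigma$ and its derivatives are exponentially small. Hence
$$|\bar\partial u|+|\nabla\bar\partial u|=O(k^{-1/2}). \tag{3.1}$$
Near $\partial V$ the section $\sigma$ is exponentially large, which gives (i).

We claim that, for large $k$,
$$|u|<\epsilon/2\quad\Longrightarrow\quad|\partial u|\ge\epsilon/2. \tag{3.2}$$
Consider a point where $|u|<\epsilon/2$. There are three cases.

- Suppose $|\sigma|\ge k^{-1/4}$. Then $|\partial\sigma|$ is at least a constant times $k^{1/4}$, while $|\partial s|$ is bounded.
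- Suppose $|\sigma|\le k^{-1}$. Then $|s|<\epsilon$ and $|\nabla\sigma|=O(k^{-1/2})$, so (T1) applies.
- Suppose $k^{-1}\le|\sigma|\le k^{-1/4}$. Then $0\le t\le(\log k)/(2\pi k)$, so the point is at distance $O(k^{-1/2}\log k)$ from its projection to $\{0\}\times Z$. At that projection $|s|<\epsilon$. By (T2) and the bound on $\nabla\nabla s$, we have $|(\partial s)|_\xi|\ge\epsilon/2$ at the original point. Finally, $\partial u$ and $\partial s$ agree on $\xi$.

This proves (3.2), and (ii) follows.

For (iii) we follow Donaldson's proof of the Lefschetz theorem. Off $\Sigma$ put $\varphi=-\log|u|$, $\gamma=\nabla u/u$ and $\gamma''=\bar\partial u/u$. Then $d\varphi=-\operatorname{Re}\gamma$ and $d\gamma=-2\pi ik\omega$, so
$$-d(d\varphi\circ J)=2\pi k\omega+2\operatorname{Im}d\gamma'',\qquad d\gamma''=\frac{d^\nabla\bar\partial u}{u}-\gamma\wedge\gamma''.$$
At a critical point of $\varphi$ we have $|\partial u|=|\bar\partial u|$. By (3.1) and (3.2), this forces $|u|\ge\epsilon/2$, and hence $d\gamma''=O(k^{-1/2})$. Therefore, at such a point,
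$$\operatorname{Hess}\varphi(v,v)+\operatorname{Hess}\varphi(Jv,Jv)=-d(d\varphi\circ J)(v,Jv)>0\qquad(v\ne0).$$
The positivity of the left side persists at the critical points of a nearby Morse function. Every real subspace of dimension greater than $n$ contains a complex line, so all indices are at most $n$. Since $\partial_t\varphi>0$ near $\partial V$ and $\varphi\to+\infty$ along $\Sigma$, statement (iii) follows. ∎

## 4. Two local constructions

For $n\ge3$, the following model is essentially the Weinstein concordance of [CMP]. For $n=2$ we use the Akbulut cork.

**Lemma 4.1.** *For each $n\ge2$ there are a compact contractible domain $H\subset\mathbb R^{2n}$, a domain $H_0\cong S^{n-1}\times D^{n+1}$ in its interior, a nondegenerate 2-form $\eta_H$ on $H$, and a contractible Liouville domain $F$, with the following properties.*

(a) *Near $C=H\setminus\operatorname{Int}H_0$ we have $\eta_H=d\lambda_C$. This makes $C$ a Weinstein cobordism from $Y=\partial H_0$ to $\partial H$ with one handle, of index $n$.*

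(b) *$Y$ is overtwisted, and $\partial H=\partial F$ as contact manifolds.*

(c) *If $n\ge3$, then $H=F$ as smooth manifolds, and $\eta_H$ is homotopic, relative to the boundary, to the symplectic form of $F$ through nondegenerate forms.*

*Proof for $n\ge3$.* Let $F$ be the standard ball, presented as a $0$-handle with a cancelling pair of Weinstein handles of indices $n-1$ and $n$. Let $H_0$ be the union of the first two handles, and let $K_0\subset\partial F$ be the belt sphere of the third.

Choose a loose Legendrian $K$ formally isotopic to $K_0$, and let $C$ be the cobordism given by (OT) for $K$. As a smooth cobordism with a homotopy class of nondegenerate forms relative to $\partial F$, it depends only on the formal isotopy class of $K$. So we may identify $C$ with $F\setminus\operatorname{Int}H_0$, relative to $\partial F$, in such a way that the two symplectic forms are homotopic relative to $\partial F$. Extending the homotopy over $H_0$ gives $\eta_H$.

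*Proof for $n=2$.* Let $F$ be the Akbulut cork. Its diagram is a symmetric link of two unknots, a dotted circle $L_1$ and a $0$-framed circle $L_2$. The linking number is one, and each component bounds a disc meeting the other in three points. This diagram has a Legendrian standard form that makes $F$ a Stein domain [AM].

In that standard form, draw a horizontal strand through the $1$-handle, above the rest of the diagram. This is a Legendrian meridian $K_0\subset\partial F$ of $L_1$, whose contact framing is the $0$-framing. Cap off the disc bounded by $L_2$, and tube two oppositely signed intersections with $L_1$. This gives a genus one Seifert surface for $K_0$ inducing the $0$-framing. Thus $tb(K_0)=0$. Parity and the Bennequin inequality give $rot(K_0)=\pm1$.

Stabilize once to get $K$ with $tb=-1$ and $rot=0$, and let $C$ be the cobordism given by (OT). Its negative end is the smooth $0$-surgery on the meridian of $L_1$. This surgery cancels $L_1$ and leaves $0$-surgery on $L_2$, so $Y\cong S^1\times S^2$.

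Put $H=(S^1\times D^3)\cup C$. It has one handle of each index $0,1,2$, and its boundary is a homology sphere. So it is a Mazur manifold: it is contractible and its double is $S^4$. Embed it in $\mathbb C^2$, preserving orientation.

It remains to show that the almost complex structure of $C$ is homotopic to the restriction of the standard one, for then it extends over $H_0$. The first obstruction lies in $H^2(C)\cong\mathbb Z$. It vanishes because $c_1(C)$ evaluates to $\pm rot(K)=0$ on the generator of $H_2(C)$. The second lies in $H^3(C)\cong H^3(\partial H)$, and is detected by Gompf's invariant $c_1^2-2\chi-3\operatorname{sign}$ of plane fields on $\partial H$ [Go2]. Both plane fields bound contractible almost complex manifolds, so this obstruction vanishes too. ∎

**Lemma 4.2.** *Let $\lambda$ be a 1-form on a $2n$-manifold containing $H_0$. Suppose that $d\lambda$ is symplectic outside $\operatorname{Int}H_0$, and that $\lambda=e^t\alpha$ on a two-sided collar of $Y=\{t=0\}$, with $t$ increasing out of $H_0$. Let $\Delta$ be a finite union of immersed Lagrangian discs outside $\operatorname{Int}H_0$, with boundary a Legendrian link in $Y$. Suppose $\Delta$ is cylindrical near $Y$ and has only transverse double points.*

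*Then $H_0\cup\Delta$ has arbitrarily small regular neighbourhoods $U$, built from handles of index at most $n$, near which $d\lambda$ has a primitive $\lambda_U$ whose Liouville field points outward along $\partial U$.*

*Proof.* By the Weinstein neighbourhood theorem, a neighbourhood of $\Delta$ is a plumbing of cotangent bundles, with coordinates $(q,p)$. Near $Y$ we may take the Liouville field to be $p\partial_p+\partial_t$.

Give the discs a metric that is a product near the boundary and Euclidean in the plumbing charts. On the discs define a vector field $v$ equal to $\kappa(t)\partial_t$ near the boundary, to $\frac12\kappa(|q|)\,q\partial_q$ in the plumbing charts, and to zero elsewhere. Here $\kappa$ is a nonincreasing cutoff equal to $1$ near $0$.

Let $\hat v$ be the cotangent lift of $v$, and put $\mathcal V=p\partial_p+\hat v$. This is a Liouville field, equal to the given one near $Y$. Near a double point it equals $\frac12(q\partial_q+p\partial_p)$, so it is well defined on a thin plumbing. It therefore defines a primitive $\lambda_U$ that extends $\lambda|_{H_0}$.

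Since $\kappa'\le0$, we have $\mathcal V(|p|^2)\ge|p|^2$. Take the union of $H_0$, a thin collar and the thin disc bundles. The field $\mathcal V$ points outward along every boundary face, and rounding the corners gives $U$.

Finally, $U$ is obtained from $H_0$ and one $0$-handle for each double point by attaching thickened punctured discs. These contribute handles of indices $1$ and $n$. ∎

## 5. The main construction

**Definition.** A *polarization* of a formally symplectic manifold $(M,J,a)$ is a closed codimension-two submanifold $D$, dual to $ja$ for some $j\ge1$, together with a symplectic form $\omega_D$ on $D$. We require that $[\omega_D]=a|_D$ and that $\omega_D$ define the induced stable complex structure, including its orientation. If $n=2$, we also require a connected summand $S^2\times S^2$ of $M$, disjoint from $D$, on which $c_1(M)$ vanishes.

**Proposition 5.1.** *Let $(M^{2n},J,a)$ be polarized.*

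*If $n\ge3$, the conclusion of Theorem A holds.*

*If $n=2$, there are arbitrarily large even $d$ and transverse sections $u$ of $A^d$ such that the following holds for every even $m\mid d$. The map $f:X_m(u)\to M$ is 2-connected. Replacing $m$ disjoint copies of $H$ in $X_m(u)$ by copies of $F$ gives a closed symplectic manifold. Outside these copies, its symplectic class is $f^*a$ and its stable complex structure is the induced one.*

*Proof.* **Step 1: a symplectic form outside a hole.** Let $\psi$ be a connection form on the normal circle bundle of $D$, with fibre integral $1$ and $d\psi=-j\omega_D$. Let $\rho$ be the squared radius. On the tubular neighbourhood $N=\{\rho\le\frac12\}$, the form
$$\omega_N=d\bigl((\rho-1)\psi\bigr)=(1-\rho)j\omega_D+d\rho\wedge\psi$$
is smooth and symplectic. Its Liouville field $(\rho-1)\partial_\rho$ points into $N$. By Lemma 2.1(a), we may homotope $J$ to be compatible with $\omega_N$ on $N$.

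If $n=2$, we enlarge $N$ to make its boundary overtwisted. In a Darboux ball of $\partial N$, choose a stabilized knot with $tb=-1$ and $rot=0$, such as a twice stabilized right-handed trefoil. Attach to $N$ the cobordism given by (OT). Smoothly, this takes the boundary sum of $N$ with the $0$-trace of a knot. The double of this trace is $S^2\times S^2$, so the enlarged $N$ embeds in $M$ using the given summand. Both first Chern classes vanish on the new $2$-cell, so $J$ can still be made compatible with $\omega_N$.

Embed $H$ in a ball in $M\setminus N$. Since $H$ is contractible, there is a nondegenerate form $\eta$ in the homotopy class of $J$ that equals $\omega_N$ on $N$ and $\eta_H$ on $H$.

Apply (EM) to $M\setminus\operatorname{Int}(N\cup H_0)$, a connected cobordism from $Y$ to $\partial N$. After scaling and inserting pieces of symplectizations, its Liouville form matches the given one near $\partial N$ and a small constant multiple of $\lambda_C$ near $Y$. Rescale the model so that this constant is $1$. Extend the Liouville form arbitrarily over $H_0$, keeping it equal to $\lambda_C$ near $Y$.

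We obtain a 1-form $\lambda$ on $M\setminus D$ whose differential extends to a closed form $\omega$ on $M$. By Stokes' theorem, $[\omega]$ is dual to $D$. Divide all forms by $j$. Now:

- $[\omega]=a$, and $\omega$ is symplectic outside $\operatorname{Int}H_0$;
- $\omega=d\lambda$ on $H$, and $\lambda=\lambda_C$ near $Y$;
- the nondegenerate form $\hat\omega$, equal to $\eta_H$ on $H_0$ and to $\omega$ elsewhere, is homotopic to $\eta$ relative to a neighbourhood of $H_0$.

**Step 2: two immersed discs and a double cover.** Let $\Gamma\subset C$ be the core disc of the handle. It is Lagrangian for $\eta$. The homotopy from $\eta$ to $\hat\omega$ provides the formal data for (GL). So there is an $\omega$-Lagrangian immersion $\iota_1:\Gamma\to \operatorname{Int}H\setminus\operatorname{Int}H_0$ that agrees with the inclusion near $Y$.

Let $\Psi$ be the short-time flow of a Hamiltonian that depends only on $t$, is supported in the two-sided collar of $Y$, and equals $e^t$ near $Y$. It preserves $H_0$, $\omega$ and $\hat\omega$. Near $Y$ it is the Reeb flow, so it displaces $\partial\Gamma$ from itself. Put $\iota_2=\Psi\circ\iota_1$. After a Lagrangian perturbation away from $Y$, the union $\Delta$ of the two images has only transverse double points. Take $U\subset\operatorname{Int}H$ and $\lambda_U$ from Lemma 4.2.

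Let $\hat U=H_0\cup\Gamma_1\cup\Gamma_2$, where the two copies of $\Gamma$ are attached by the boundary values of $\iota_1$ and $\iota_2$. Each $H_0\cup\Gamma_i$ is contractible, so $\hat U$ is simply connected. The space $H_0\cup\Delta$ is obtained from $\hat U$ by identifying finitely many pairs $\{x,y\}$. Hence $\pi_1U$ is free.

Define a double cover of $H_0\cup\Delta$ by making the following identifications in $\hat U\times\mathbb Z/2$:
$$(x,e)\sim\begin{cases}(y,e+1)&\text{if $x,y$ lie on the same disc},\\ (y,e)&\text{if $x,y$ lie on different discs.}\end{cases}$$
Let $w\in H^1(U;\mathbb Z/2)$ classify it. The two sets
$$(H_0\cup\Gamma_1)\times\{0\}\qquad\text{and}\qquad(H_0\cup\Gamma_2)\times\{1\} \tag{5.1}$$
embed disjointly in this cover, because no identification involves two points of their union.

**Step 3: a branch locus inducing $w$.** The form $\beta=\lambda-\lambda_U$ is closed near $U$. Since $\pi_1U$ is free, $w$ has integral lifts. These lifts, divided by $q$, form an $O(1/q)$-dense subset of $H^1(U;\mathbb R)$.

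Fix a large even $q$. Add to $\lambda$ a small 1-form, supported in $\operatorname{Int}H$ and closed near $U$, so that $[q\beta]$ becomes an integral lift of $w$. This changes $\omega$ and $\hat\omega$ by a small exact form that vanishes near $U$. We keep the same notation.

Give $A$ a unitary connection of curvature $-2\pi i\omega$. Over the contractible set $H$ it has a unit section $\zeta_0$ with $\nabla\zeta_0=-2\pi i\lambda\otimes\zeta_0$. Near $U$ choose a circle-valued function $h$ with $dh/h=2\pi iq\beta$. Then $\zeta=h\zeta_0^q$ satisfies
$$\nabla\zeta=-2\pi i\,q\lambda_U\otimes\zeta .$$

Apply Proposition 3.1 to $V=M\setminus\operatorname{Int}U$, the form $q\omega$, and $L=A^q$. Take $k$ large and odd, and put $d=qk$. By (i), the resulting section $u$ of $A^d$ extends over $U$ with $\operatorname{Re}(u/\zeta^k)>0$.

The map $u/\zeta_0^d:U\to\mathbb C^*$ is homotopic to $h^k$. Since $k$ is odd, the restriction of $X_2(u)\to M$ to $U$ is the double cover classified by $w$.

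Fix an even $m\mid d$ and put $X=X_m(u)$. Over $U$, the map $X\to X_2(u)$ given by $z\mapsto z^{m/2}$ is an unbranched covering. The sets (5.1) are contractible, so they lift. Thus **each of the $m$ copies of $H_0$ in $X$ has an embedded lift of $\iota_1$ or $\iota_2$ attached to it, and the resulting $m$ sets are disjoint.**

**Step 4: forms on $X$.** We use the standard construction for branched covers (compare [Go3]), keeping track of the homotopy class. Extend the almost complex structure from Proposition 3.1 over $U$, compatibly with $\hat\omega$.

Let $\pi:E=A^{d/m}\to M$ be the projection, and let $\psi_E$ be the angular form of the connection. Put $\tau=d\bigl(\kappa(|z|^2)|z|^2\psi_E\bigr)$. Choose the cutoff $\kappa$ to equal $1$ near $0$, with support so small that $\tau|_X$ vanishes near $f^{-1}(U)$. Along the zero section, $\tau$ is the fibre area form. Set
$$\Omega=f^*\omega+\varepsilon\tau|_X,\qquad\hat\Omega=f^*\hat\omega+\varepsilon\tau|_X .$$

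For $r\in[0,1]$, consider the oriented subbundles
$$T_r=\ker\bigl(mz^{m-1}\nabla z-\partial u-r\bar\partial u\bigr)\subset TE|_X .$$
The defining map is onto: where $z\neq0$ this follows from its first term, and where $z=0$ from (ii). We have $T_1=TX$, and $T_0$ is a complex subbundle.

Where $z\ne0$, the projection $T_r\to TM$ is an orientation-preserving isomorphism, so $\pi^*\hat\omega^n>0$ on $T_r$. Where $z=0$, the space $T_r$ is the sum of the fibre of $E$ and a symplectic subspace of $TM$ of codimension two. There $\pi^*\hat\omega^n=0$ and $\pi^*\hat\omega^{n-1}\wedge\tau>0$ on $T_r$. Now
$$(\pi^*\hat\omega+\varepsilon\tau)^n=\pi^*\hat\omega^n+\varepsilon\bigl(n\,\pi^*\hat\omega^{n-1}\wedge\tau+O(\varepsilon)\bigr).$$
By compactness, this is positive on every $T_r$ for small $\varepsilon>0$.

The same argument applies while $\tau$ is deformed linearly to the vertical area form defined by the connection. At the end of that deformation, the form is compatible with the complex structure of $T_0$.

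Hence $\hat\Omega$ is nondegenerate and defines the induced stable complex structure on $X$. The form $\Omega$ is closed, represents $f^*a$, and equals $\hat\Omega$ outside the $m$ copies of $\operatorname{Int}H_0$. The ramification locus is symplectic for $\Omega$.

**Step 5: filling the holes.** Consider one copy of $H_0$ in $X$ with its embedded disc. Identify it with the model $H_0$ by the lift of the identity if the disc lifts $\iota_1$, and by the lift of $\Psi$ if the disc lifts $\iota_2$. We obtain an embedding of $H_0\cup\Gamma$. It pulls $\hat\Omega$ back to $\eta_H$ near $H_0$, and it is Lagrangian on $\Gamma$.

By the relative Weinstein neighbourhood theorem, this embedding extends to a neighbourhood of $H_0\cup\Gamma$ in $H$, still pulling $\hat\Omega$ back to $\eta_H$. Push $\partial H$ into that neighbourhood along the backward Liouville flow. This gives a smaller copy $H'\subset X$ of $H$, with convex boundary contactomorphic to $\partial F$. The $m$ copies of $H'$ can be taken disjoint from each other and from the ramification locus.

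Inside the completion of $F$, choose the domain whose boundary contact form is that of $\partial H'$. Replace $H'$ by this domain, for each of the $m$ copies. The result is a closed symplectic manifold $X^*$.

If $n\ge3$, Lemma 4.1(c) identifies $X^*$ with $X$, by the identity outside the copies of $H'$. It also shows that the new symplectic form is homotopic to $\hat\Omega$. Its class is $f^*a$, because $H^2(H',\partial H')=0$.

**Step 6: connectivity.** By Lemma 4.2 and Proposition 3.1(iii), the complement of an open tubular neighbourhood of $\Sigma=u^{-1}(0)$ in $M$ is built from handles of index at most $n$. Dually, up to homotopy, $M$ is obtained from $\Sigma$ by attaching cells of dimension at least $n$.

Then $X$ is obtained from the same $\Sigma$ by attaching the lifts of these cells. All lifts of an $n$-cell have the same attaching map into $\Sigma$. So $f$ is an isomorphism on $\pi_i$ for $i<n$. Choosing one lift of each $n$-cell gives a section over the union of $\Sigma$ and the $n$-cells, so $f$ is onto on $\pi_n$. ∎

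## 6. Polarizations exist

We need two lemmas to start the induction.

**Lemma 6.1.** *Let $M$ be a closed connected stably complex four-manifold, and let $a\in H^2(M;\mathbb Z)$ satisfy $a^2>0$. After connected sum with stably framed copies of $S^2\times S^2$, there is a connected surface $D$, dual to some $ja$ with $j\geq1$, such that*
$$\chi(D)+D\cdot D=c_1\cdot D.$$
*The surface can be taken disjoint from one of the added summands.*

*Proof.* Let $S$ be a connected surface dual to $a$, and put $e=a^2$. Identify a neighbourhood of $S$ with $A|_S$. For large $j$, choose a section $s$ of $A^j|_S$ with exactly two zeros, with local models $x$ and $x^{je-1}$.

The surface $\{z^j=s\}$ is connected and dual to $ja$. It is smooth except at one point, where it is the cone on a torus knot. Its Euler characteristic is $j\chi(S)-2(j-1)$.

A knot with Arf invariant zero bounds a null-homologous disc in $B^4\#p(S^2\times S^2)$ for some $p$; see [CN]. Adding a trefoil if necessary, we see that every knot bounds a null-homologous surface of genus at most one in such a manifold. Replace the cone by such a surface. We obtain a smooth connected surface dual to $ja$, with Euler characteristic $O(j)$.

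The required Euler characteristic is $j\,c_1\cdot a-j^2e$. It is even, and for large $j$ it is smaller than the one we have. Add trivial handles to reach it, and then add one more summand. ∎

A stable complex structure on an oriented surface is determined by $c_1$. So if the four-manifold has $\delta=0$, then $D$, with an area form in the class $a|_D$, is a polarization. Further connected sums, away from $D$ and the spare summand, preserve the conclusion of the lemma.

**Lemma 6.2.** *For $n=2$, there is a diffeomorphism $F\times D^2\to H\times D^2$ that is the identity on $\partial F\times D^2$.*

*Proof.* The manifold $F\cup_\partial -H$ is a homotopy four-sphere, so it bounds a contractible five-manifold $T$ [KM]. View $T$ as an $h$-cobordism from $F$ to $H$ relative to the boundary. Since $\mathrm{Wh}(\mathbb Z)=0$, the six-dimensional $h$-cobordism $T\times S^1$ is a product. Thus $F\times S^1\cong H\times S^1$ relative to the boundary.

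Extend this diffeomorphism by the identity on $\partial F\times D^2$. We get a diffeomorphism $\partial(F\times D^2)\to\partial(H\times D^2)$. Both six-manifolds are contractible with simply connected boundary, hence are balls. Every diffeomorphism of $S^5$ extends over the ball, because $\Theta_6=0$ [KM]. ∎

**Proposition 6.3.** *Every formally symplectic manifold $(M,J,a)$ of dimension $2n\ge6$ has a polarization.*

*Proof.* We use induction on $n$. Choose a connected oriented submanifold $D_0$ dual to $a$, with its induced stable complex structure. Then $a^{n-1}[D_0]>0$.

The manifolds $S^1\times S^{2n-3}$ and $S^2\times S^{2n-4}$ embed in a ball of $M$. Ambient connected sum with them leaves the homology class and the Chern numbers of $D_0$ unchanged. It changes $\chi(D_0)$ by $-2$ and $+2$, respectively. If $n=3$, first perform the sums required by Lemma 6.1. In all cases, use further sums to arrange $\delta(D_0)=0$.

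By Lemma 2.1(b), $D_0$ is now formally symplectic. It is polarized, by Lemma 6.1 if $n=3$ and by induction if $n>3$.

Apply Proposition 5.1 to $D_0$, with $m=d$. The cover $X=X_d(u)$ lies in the total space of $A|_{D_0}$, which we identify with a tubular neighbourhood of $D_0$ in $M$. In $M$ it is dual to $da$. The stable complex structures induced on $X$ from $A|_{D_0}$ and from $M$ agree. If $n>3$, then $X$ is the required polarization.

If $n=3$, it is $X^*$ that is symplectic. Over each copy of $H$ in $X$, a tubular neighbourhood of $X$ in $M$ is $H\times D^2$. By Lemma 6.2, we can replace $H\times\{0\}$ inside it by $F\times\{0\}$. This embeds $X^*$ in $M$, in the same homology class.

The symplectic class of $X^*$ equals $a|_{X^*}$ outside the copies of $F$, and hence everywhere. Its stable complex structure also agrees with the induced one outside these copies. The only obstructions to extending this agreement lie in $H^4(F,\partial F;\pi_4(SO/U))$. They vanish because $\pi_4(SO/U)=0$. So $X^*$ is a polarization. ∎

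**Proof of Theorem A.** Combine Propositions 6.3 and 5.1. ∎

**Proof of Theorem B.** Take a polarization and repeat Step 1, with a ball in place of $H_0$. Give its boundary an overtwisted contact structure in the class determined by $J$ [BEM]. After applying (EM), attach the negative half of the symplectization. ∎

## 7. Applications

**Proof of Theorem C.** By Serre's theorem, framed bordism agrees rationally with homology. So a positive multiple of $\mu$ is represented by a map $M\to B$ from a closed stably framed manifold. By surgery below the middle dimension [Wa, Chapter 1], we may take $M$ connected and the map $\ell$-connected. If $n=2$, also apply Lemma 6.1.

Connected sums with $(n-1)$-connected stably complex manifolds $Q$ preserve these properties of the map, if we collapse $Q$ to a point. By (2.1), such a sum changes $\delta$ by $\delta(Q)+1$. For the stably framed $S^n\times S^n$, the change is $+1$ when $n$ is odd and $-1$ when $n$ is even. To reach $\delta=0$, it suffices to find a $Q$ that gives a change of the opposite sign.

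- For odd $n$, take $S^{2n}$ with a stable complex structure having $c_n<0$. One exists because $\widetilde{KO}(S^{2n})$ is finite and $c_n$ is injective on $\widetilde K(S^{2n})\cong\mathbb Z$. The change is $c_n/2<0$.
- For $n=2$, take a K3 surface. The change is $1$.
- For $n=2i\ge4$, take a closed $(n-1)$-connected almost parallelizable manifold with nonzero definite intersection form, obtained from $E_8$-plumbings. Let $Q$ be the connected sum of two copies. Its stable tangent bundle is pulled back from a complex bundle on $S^{2n}$, so $|p_i|=2|c_n|$. The signature theorem gives $b_n=s_i|p_i|$, where $s_i=(2^{2i}-2)\pi^{-2i}\sum_{r\ge1}r^{-2i}<\frac12$. Hence $|c_n|>b_n$. Orient $Q$ so that $c_n[Q]>0$. The change is $(c_n-b_n)/2>0$.

Now $M$ is formally symplectic, and it is polarized if $n=2$. For $n\ge3$, compose the double cover of Theorem A with $M\to B$. For $n=2$, use Proposition 5.1. The identity outside the contractible pieces extends to a homotopy equivalence $X^*\to X$, and we compose $X^*\to X\to M\to B$. ∎

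**Proof of Corollary D.** Apply Theorem C with $\ell=n$ to $B=K\times\mathbb{CP}^\infty$. Take $a$ to be the hyperplane class and $\mu=[\mathrm{pt}\times\mathbb{CP}^n]$. The circle bundle $P\to X$ with Euler class $f^*a$ is a regular K-contact manifold, by the Boothby–Wang construction [BG]. It is the pullback of $K\times S^\infty\to B$. Hence $P\to K\times S^\infty\simeq K$ is $n$-connected.

Now let $n\ge3$ and $K=S^{n-1}$, so that $P$ is $(n-2)$-connected. If $n$ is even, then $b_{n-1}(P)=1$ is an odd Betti number in an odd degree.

If $n$ is odd, then $H^{n-2}(X;\mathbb R)=0$. The space $H^{n-1}(X;\mathbb R)$ has a basis consisting of $[\omega]^{(n-1)/2}$ and the class $x$ pulled back from $S^{n-1}$. The class $x[\omega]$ pairs trivially with both basis elements, by the choice of $\mu$ and because $x^2=0$. So $x[\omega]=0$, and multiplication by $[\omega]$ has a one-dimensional kernel on $H^{n-1}(X;\mathbb R)$. The Gysin sequence gives $b_n(P)=b_n(X)+1$. This is odd, because the intersection form of $X$ is skew-symmetric.

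In both cases $P$ has an odd Betti number in an odd degree at most $n$. By [CDY, Theorem 5.2], no closed manifold homotopy equivalent to $P$ is Sasakian, or even has a contact form with the Hard Lefschetz property. ∎

**Proof of Corollary E.** (1) If $\omega$ vanishes on $\pi_2X$, then $[\omega]$ is pulled back from a class $a\in H^2(\pi_1X;\mathbb R)$, and $a^n\ne0$.

Conversely, suppose $a^n\ne0$, and choose $\mu\in H_{2n}(G;\mathbb Q)$ with $\langle a^n,\mu\rangle>0$. Since $H_2(G)$ is finitely generated, we may perturb and rescale $a$ to be integral while keeping this inequality. Apply Theorem C to $K(G,1)$ with $\ell=2$.

(2) By [Su], there is a finite simply connected complex $B$ with $H^*(B;\mathbb Q)\cong R$. Rescale $a$ to be integral, and apply Theorem C with $\ell=n$. The map $f^*$ is nonzero in the top degree, so it is injective by Poincaré duality. It is bijective in degrees below $n$ by connectivity, and hence in degrees above $n$ by duality. ∎
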